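# Growth of Sobolev norms for the cubic Klein–Gordon equation on the three-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing cubic Klein–Gordon equation on $\mathbb T^3$ has smooth solutions that start arbitrarily small in $H^s\times H^{s-1}$ and later become arbitrarily large. This holds for every $s>1$ when the mass is a positive rational or is generic in the sense of Baire. It holds for every positive mass when $1<s<2$.

## 1. Introduction

Consider real solutions of
$$u_{tt}-\Delta u+m^2u+u^3=0,\qquad x\in\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3,\quad m>0. \tag{1}$$
It is classical that smooth data give global smooth solutions, which depend continuously on the data and on $m$. We use normalized measure on $\mathbb T^3$ and write $\|u(t)\|_s^2=\|u(t)\|_{H^s}^2+\|u_t(t)\|_{H^{s-1}}^2$. The energy controls $\|u(t)\|_1$. Whether higher norms can grow is one of the problems Bourgain posed for Hamiltonian PDE [5].

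### Previous results

For the cubic Schrödinger equation on $\mathbb T^2$, Colliander, Keel, Staffilani, Takaoka and Tao [9] constructed solutions that go from arbitrarily small to arbitrarily large $H^s$ norm, for $s>1$. Guardia and Kaloshin [14] estimated the time of growth. Chen recently obtained unbounded orbits for that equation [6] and for the half-wave equation on the circle [7].

For wave and Klein–Gordon equations less is known.

- Bourgain [4] obtained growth after perturbing the Laplacian, and Giuliani [12] for specially chosen nonlinearities. Kuksin [16] studied energy flow in a strongly nonlinear regime.
- Giuliani, Guardia, Martín and Pasquali [13] constructed chaotic exchanges of energy for the cubic wave equation on $\mathbb T^2$. They note that these do not give Sobolev growth, and explain in their §1.2 the obstacles to transferring the construction of [9].
- Long-time stability holds for almost every mass [2, 3], and Feola and Massetti [11] give upper bounds for all masses. In [2], which treats Zoll manifolds, the authors ask what happens for the exceptional masses.

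To my knowledge, the analogue of the theorem of [9] for (1) was open for every $m$ and every $s>1$.

### New results

Call $(m,s)$ *unstable* if for all $\delta,K>0$ there are a smooth solution of (1) and a time $T>0$ with
$$\|u(0)\|_s<\delta,\qquad \|u(T)\|_{H^s}>K.$$

**Theorem 1.** *The pair $(m,s)$ is unstable in each of the following cases.*

(a) *$m>0$ is rational and $s>1$. This includes the standard equation $m=1$.*

(b) *$m>0$ is arbitrary and $1<s<2$.*

(c) *$s>1$ and $m$ lies in a dense $G_\delta$ subset of $(0,\infty)$ that does not depend on $s$.*

For rational masses, any prescribed amplification already occurs on the time scale of the local theory.

**Theorem 2.** *Let $m>0$ be rational, $s>1$ and $K>1$. There is $C$ such that for every small $\delta>0$ some smooth solution satisfies $\|u(0)\|_s\le\delta$ and $\|u(T)\|_{H^s}\ge K\delta$ at a time $T\le C\delta^{-2}$.*

Both theorems extend to $\mathbb T^d$, $d\ge3$, by adding dummy variables. We do not treat $m=0$, $d\le2$, or $s\ge2$ for the remaining masses. We do not construct a single unbounded orbit.

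### Method

The passage from (1) to a finite system uses the idea of Baumstark and Jahnke [1], who build on [8, 15]. One puts the wave on a high-frequency carrier, keeps the non-resonant third harmonic in the ansatz, and controls the error in the Wiener algebra up to the nonlinear time scale. In [1] this improves the accuracy of envelope approximations. We apply it to many carriers on a parabolic section of the mass hyperboloid, where the resonances are planar rectangles.

The resulting system differs from that of [9] in an essential way. Its nonlinear frequency shift depends on the mode, cannot be removed by a gauge transformation, and detunes long cascades. The main new step is a configuration in which this detuning cancels (§3.3). The use of rectangles in generic position comes from [9]. Rectangles sharing a common vertex also appear in [6].

## 2. The resonant system

For $y\in\mathbb R^2$ put $\hat y=(1,y,|y|^2)$. For a finite set $\Lambda\subset\mathbb R^2\setminus\{0\}$ consider
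$$i|y|^2z_y'=\sum_{\substack{y_1,y_2,y_3\in\Lambda\\ \hat y_1-\hat y_2+\hat y_3=\hat y}}z_{y_1}\bar z_{y_2}z_{y_3},\qquad y\in\Lambda. \tag{2}$$
The constraint says that $y,y_1,y_2,y_3$ form a possibly degenerate rectangle. Put $w_y=|y|^2$ and $M=\sum|z_y|^2$. Separating the degenerate rectangles gives
$$iw_yz_y'=(2M-|z_y|^2)z_y+2\sum z_{y_1}\bar z_{y_2}z_{y_3}. \tag{3}$$
The last sum is over nondegenerate rectangles in $\Lambda$ with diagonals $\{y,y_2\}$ and $\{y_1,y_3\}$. Solutions are global because $\sum w_y|z_y|^2$ is conserved. Define
$$\mathcal N(\tau)=\sum_y w_y^{2s}|z_y(\tau)|^2 .$$

Call $\Lambda$ *closed* if, whenever $\sum_{y\in\Lambda}e_y\hat y=\hat Y$ with integers $e_y$ and $\sum|e_y|\le80$, the point $Y$ belongs to $\Lambda$.

**Proposition 3.** *Let $s>1$ and $\Gamma>0$. There are a finite closed set $\Lambda\subset\mathbb Z^2$ with all $|y|^2$ odd, a solution of (2), and $\tau_*>0$ such that $\mathcal N(\tau_*)>\Gamma\mathcal N(0)>0$.*

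System (3) makes sense for any finite set of labels, with positive weights and a list of rectangles. We prove growth for such an abstract system in §3 and realize it in $\mathbb Z^2$ in §4.

The labels are $q^\pm$, $r^\pm$, and $2L$ disjoint *ladders*, each consisting of $a_0,\dots,a_n$ and $p_0,\dots,p_{n-1}$. There are $L$ ladders attached to $q^+$ and $L$ attached to $q^-$. The rectangles, listed by their diagonals, are
$$\{r^+,q^-\},\{r^-,q^+\}\qquad\text{and}\qquad\{a_j,p_j\},\{a_{j+1},q\}\quad(0\le j<n), \tag{4}$$
where $q$ is the label to which the ladder is attached.

## 3. Growth in the abstract system

### 3.1 Transport along a ladder

**Lemma 4.** *Let $1=\gamma_0\ge\dots\ge\gamma_{n-1}>0$. Consider the real system*
$$x_j'=\beta_{j-1}x_{j-1}-\beta_jx_{j+1}\quad(0\le j\le n),\qquad \beta_j'=-\gamma_j^2x_jx_{j+1}\quad(0\le j<n),$$
*where variables with other indices are zero. Take $x(0)=(1,0,\dots,0)$ and $\beta_j(0)=\sqrt2$. If $n$ exceeds an absolute constant, then $X=\sum jx_j^2$ satisfies $X(n/6)\ge n/20$.*

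*Proof.* Put $\rho_j=x_j^2$ and $S_j=\sum_{i>j}\rho_i$. Then
$$\sum\rho_j=1,\qquad S_j'=2\beta_jx_jx_{j+1},\qquad \beta_j^2=2-\gamma_j^2S_j\in[1,2].$$
Differentiate $X'=2\sum\beta_jx_jx_{j+1}$. The terms containing $x_{j-1}x_{j+1}$ cancel, leaving
$$\tfrac12X''=\sum_{j=0}^n(\beta_j^2-\beta_{j-1}^2)\rho_j-\sum_{j<n}\gamma_j^2\rho_j\rho_{j+1}.$$
We have $\beta_0^2=1+\rho_0$ and $-\beta_{n-1}^2=-2+\gamma_{n-1}^2\rho_n$. For $0<j<n$, monotonicity of $\gamma$ gives $\beta_j^2-\beta_{j-1}^2\ge\gamma_{j-1}^2\rho_j$. It also gives
$$\sum_{j<n}\gamma_j^2\rho_j\rho_{j+1}\le\tfrac12\sum_{j<n}\gamma_j^2(\rho_j^2+\rho_{j+1}^2)\le\rho_0^2+\sum_{j\ge1}\gamma_{j-1}^2\rho_j^2 .$$
Hence $X''\ge2\rho_0-4\rho_n$.

Next, $W=\sum4^j\rho_j$ satisfies $W'=6\sum4^j\beta_jx_jx_{j+1}\le3\sqrt2\,W$. Thus $\rho_n\le(3/4)^n$ on $[0,n/6]$. Also $|\rho_0'|\le\sqrt2$, so $\rho_0\ge1/2$ on $[0,1/3]$.

Since $X'(0)=0$, we get $X'\ge-n(3/4)^n$ on $[0,1/3]$ and $X'\ge1/3-n(3/4)^n$ on $[1/3,n/6]$. Therefore $X(n/6)\ge n/18-O(1)$. ∎

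### 3.2 The weights

Give $q^\pm$ weight $1$ and $r^\pm$ weight $b^2$, where $0<b<1$. In every ladder give $a_j$ weight $N_j$ and $p_j$ weight $\varpi_j$. Starting from $N_0\ge10$, we require
$$N_{j+1}=N_j+\varpi_j-1,\qquad \frac1{\varpi_j}+\frac1{N_j}-\frac1{N_{j+1}}=\alpha. \tag{5}$$

First let $\alpha=1/2$. For $N\ge10$, the function $\varpi\mapsto1/\varpi+1/N-1/(N+\varpi-1)$ has negative derivative. It exceeds $1/2$ at $\varpi=2$. At $\varpi=2+1/N$ it is at most $1/2-1/(4N+2)+1/N^2<1/2$. So (5) has a solution with $2<\varpi_j<2+1/N_j$, and then
$$N_0+j\le N_j\le N_0+2j.$$
The numbers
$$c_j=(N_jN_{j+1}\varpi_j)^{-1/2}$$
decrease, because $N_{j+2}\varpi_{j+1}\ge2N_j+4>N_j\varpi_j$.

For fixed $N_0$ and $n$, the implicit function theorem continues this solution to $\alpha$ near $1/2$. We take $\alpha=1/2+1/L$ with $L$ large.

### 3.3 Cancellation of the detuning

Let $\Theta'=2M$. We seek a solution of (3) of the form
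$$z_{r^\pm}=\sqrt R\,e^{-i\Theta_r},\qquad z_{q^\pm}=\pm Qe^{-i\alpha\Theta},\qquad z_{a_j}=\frac{A_je^{-i\Theta/N_j}}{\sqrt{LN_j}},\qquad z_{p_j}=\pm\frac{B_je^{-i\Theta/\varpi_j}}{\sqrt{L\varpi_j}}.$$
Here $R>0$ is constant, and the last sign is that of the label $q^\pm$ to which the ladder is attached.

Both equations for $r^\pm$ reduce to $b^2\Theta_r'=2M-R-2|Q|^2$, which defines $\Theta_r$. By (5) the phases in the other equations match, and those equations become
$$\begin{aligned}
iQ'&=DQ+\frac2{\sqrt L}\sum_jc_jA_jB_j\bar A_{j+1},\\
iA_j'&=-\frac{|A_j|^2A_j}{LN_j^2}+\frac2{\sqrt L}\big(c_jQA_{j+1}\bar B_j+c_{j-1}\bar QA_{j-1}B_{j-1}\big),\\
iB_j'&=-\frac{|B_j|^2B_j}{L\varpi_j^2}+\frac2{\sqrt L}c_jQA_{j+1}\bar A_j,
\end{aligned}\tag{6}$$
where $D=2(1-\alpha)M-2R-|Q|^2$. This system does not involve $b$. We must make the detuning $D$ much smaller than the coupling $L^{-1/2}$.

Put $\Phi_j=4L^{-1/2}c_j\operatorname{Im}(A_jB_j\bar A_{j+1}\bar Q)$. Then
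$$(|Q|^2)'=\sum\Phi_j,\qquad(|A_j|^2)'=\Phi_{j-1}-\Phi_j,\qquad(|B_j|^2)'=-\Phi_j.$$
By (5), the quantity
$$G=\alpha|Q|^2+\sum|A_j|^2/N_j+\sum|B_j|^2/\varpi_j$$
is conserved. Since $M=2R+2G+2(1-\alpha)|Q|^2$,
$$D=4(1-\alpha)G-2(2\alpha-1)R+(1-2\alpha)(3-2\alpha)|Q|^2.$$
Choose $R=2(1-\alpha)G/(2\alpha-1)$. Then $D=(1-2\alpha)(3-2\alpha)|Q|^2=O(|Q|^2/L)$.

Now use the time $\tilde\tau=2\tau/\sqrt L$ and let $L\to\infty$. The vector field of (6) converges, in $C^1$ on bounded sets, to that of
$$i\dot Q=\sum c_jA_jB_j\bar A_{j+1},\qquad i\dot A_j=c_jQA_{j+1}\bar B_j+c_{j-1}\bar QA_{j-1}B_{j-1},\qquad i\dot B_j=c_jQA_{j+1}\bar A_j,$$
with the weights for $\alpha=1/2$. Let $\gamma_j=c_j/c_0$ and take the solution of Lemma 4. Substitution shows that
$$A_j=x_j(t),\qquad B_j=i\beta_j(t)/\gamma_j,\qquad Q=\sqrt{1+X(t)},\qquad \frac{dt}{d\tilde\tau}=c_0Q \tag{7}$$
solves the limit system. Since $Q\ge1$, it reaches $t=n/6$ in finite time.

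### 3.4 The growth

For our ansatz,
$$\tfrac12\mathcal N=Rb^{4s}+\mathcal N_0,\qquad \mathcal N_0=|Q|^2+\sum N_j^{2s-1}|A_j|^2+\sum\varpi_j^{2s-1}|B_j|^2.$$
Take integers $\kappa\ge1$ and $N_0$, and let $n=\kappa N_0$. For the solution (7), $|B_j(0)|^2=2/\gamma_j^2\le27\kappa^2$. So initially
$$\mathcal N_0\le1+N_0^{2s-1}+C_s\kappa^3N_0.$$
At $t=n/6$, Jensen's inequality and Lemma 4 give
$$\mathcal N_0\ge\Big(\sum N_jx_j^2\Big)^{2s-1}\ge(\kappa N_0/20)^{2s-1}.$$

Choose the parameters in the following order.

1. Choose $\kappa$ with $(\kappa/20)^{2s-1}>8\Gamma$.
2. Choose $N_0$ so large that Lemma 4 applies and the initial value of $\mathcal N_0$ is at most $2N_0^{2s-1}$. This uses $s>1$.
3. Choose $L$ so large that, for the solution of (6) with the same data, the initial and final values of $\mathcal N_0$ are within $1$ of those for (7).
4. Choose $b$ with $Rb^{4s}\le1$.

The resulting solution of (3) satisfies $\mathcal N(\tau_*)>\Gamma\mathcal N(0)$ for some $\tau_*>0$. By continuous dependence, this inequality persists under all sufficiently small changes of the individual weights, including changes that break the symmetry between ladders.

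## 4. Placing the frequencies

Let $V^\perp$ be the rotation of $V$ by a right angle. Set
$$q^\pm=(c,\pm b),\qquad r^\pm=(c',\pm b).$$
Give each ladder its own parameters $V_0\in\mathbb R^2$ and $t_0,\dots,t_{n-1}\in\mathbb R$, and put
$$V_{j+1}=V_j+t_jV_j^\perp,\qquad a_j=q+V_j,\qquad p_j=q+t_jV_j^\perp.$$
Every label is now a polynomial function of the parameters. We write $\equiv$ for identities in the parameters. In particular,
$$\hat a_j+\hat p_j\equiv\hat a_{j+1}+\hat q,\qquad \hat r^++\hat q^-\equiv\hat r^-+\hat q^+. \tag{8}$$

The weights of §3 are attained at a real parameter value. Take $c=\sqrt{1-b^2}$, $c'=0$ and $|a_0|^2=N_0$. If $|a_j|^2=N_j$, then $V_j\neq0$. Since $|q|^2=1<\varpi_j$, we can choose $t_j$ with $|p_j|^2=\varpi_j$. Then $|a_{j+1}|^2=N_{j+1}$ by (5) and (8).

Call $q^+,q^-,r^+$ and all the $a_j$ *basic*. By (8), the other labels can be eliminated from any integer combination.

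**Lemma 5.** *Let the $e_y$ be integers.*

(i) *If $\sum e_y=0$ and $\sum e_yy\equiv0$, with sums over basic labels, then all $e_y$ vanish.*

(ii) *No two labels coincide identically. The only identities $y_1+y_3\equiv y_2+y_4$ among four distinct labels are those of (4).*

(iii) *If $\sum e_y\hat y\equiv\hat Y$, then $Y$ is identically equal to a label.*

*Proof.* (i) If a ladder occurs, let $a_J$ be its highest occurring label. It depends on $t_{J-1}$, or on $V_0$ if $J=0$, and no other occurring label does. This is impossible. Finally, $q^+,q^-,r^+$ are generically affinely independent.

(ii) By (i), an identity of either kind is an integer combination of the relations (8). Suppose the relations of some ladder occur with coefficients $f_j$, not all zero. Then $p_j$ has coefficient $f_j$, and $a_j$ has coefficient $f_j-f_{j-1}$, where $f_{-1}=f_n=0$. So at least one $p_j$ and two $a_j$ occur. This rules out two-label identities, and shows that a four-label identity involves at most one ladder.

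If two $p_j$ occurred, exactly two $a_j$ would occur. Then $f$ would be constant on an interval and zero elsewhere, and the four coefficients would not sum to zero. So at most one ladder relation occurs. It cannot be combined with the relation containing $r^\pm$, since that gives at least five labels.

(iii) We may assume that only basic labels occur. The hypothesis says
$$\sum e_y=1,\qquad \Big|\sum e_yy\Big|^2\equiv\sum e_y|y|^2, \tag{9}$$
which is invariant under a common translation of the points.

If no ladder occurs, translate $q^+$ to the origin. The vectors $q^--q^+$ and $r^+-q^+$ are orthogonal and have independent lengths. Hence their coefficients lie in $\{0,1\}$, and $Y\in\{q^\pm,r^\pm\}$.

Otherwise let $a_J$ be the highest occurring label of some ladder, with coefficient $e\ne0$, and write $Y=ea_J+S$. The terms of (9) containing $a_J$ are
$$(e^2-e)|a_J|^2+2e\,S\cdot a_J.$$
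If $J=0$, varying $V_0$ gives $e=1$ and $S\equiv0$, so $Y\equiv a_0$.

If $J\ge1$, varying $t_{J-1}$ gives $e=1$ and $S\cdot V_{J-1}^\perp\equiv0$. Write $S=S_0+\sum_{j<J}e_{a_j}V_j$, with $S_0$ independent of this ladder's parameters. The part of $S\cdot V_{J-1}^\perp$ that is linear in $V_0$ gives $S_0\equiv0$. For $l\le J-2$, set all $t_j$ except $t_l$ to zero. This gives $t_l|V_0|^2\sum_{j\le l}e_{a_j}\equiv0$. Thus $S\equiv f(a_{J-1}-q)$ with $f=e_{a_{J-1}}$.

By (i), the combination is $\hat a_J+f(\hat a_{J-1}-\hat q)$. After translating $q$ to the origin, (9) reads $(f^2+f)|V_{J-1}|^2\equiv0$. So either $f=0$ and $Y\equiv a_J$, or $f=-1$ and $Y\equiv p_{J-1}$. ∎

*Proof of Proposition 3.* For integer vectors with $\sum|e_y|\le80$, consider the polynomials
$$\sum e_yy\quad\Big(\text{if }\sum e_y=0\Big),\qquad \Big|\sum e_yy\Big|^2-\sum e_y|y|^2\quad\Big(\text{if }\sum e_y=1\Big).$$
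Remove from parameter space the zero sets of those that are not identically zero. An open dense set remains. On it, by Lemma 5, the labels are distinct points, they form a closed set, and their nondegenerate rectangles are exactly those of (4).

Let $\mathbb Z_{(2)}$ be the ring of rationals with odd denominator. Parameter values with $c,c'\in1+2\mathbb Z_{(2)}$ and all other coordinates in $2\mathbb Z_{(2)}$ are dense. Choose one in the open dense set, so close to the real value above that the growth of §3.4 persists.

Every point is then congruent to $(1,0)$ modulo $2\mathbb Z_{(2)}^2$. Multiply all points by an odd common denominator. This gives $\Lambda\subset\mathbb Z^2$ with all $|y|^2$ odd. It only rescales time in (2) and multiplies $\mathcal N$ by a constant. ∎

System (2) is invariant under $z\mapsto cz(c^2\tau)$ for $c>0$. Given $\delta$ and $K$, we may therefore arrange
$$\mathcal N(0)=\delta^2/5,\qquad \mathcal N(\tau_*)>K^2. \tag{10}$$

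## 5. Rational masses

Fix $\Lambda,z,\tau_*$ from Proposition 3. Constants may depend on them and on $m,s$. Let $m>0$ be rational, and let $\lambda$ be a large integer such that $P=\lambda^2/(2m)$ is an integer. Define the carriers
$$k(y)=(P|y|^2,\lambda y)\in\mathbb Z^3.$$
Their frequencies are exactly $\sqrt{|k(y)|^2+m^2}=P|y|^2+m$.

**Proposition 6.** *For large $\lambda$ and small $\varepsilon>0$ there is a smooth solution of (1) such that, with $T=2P\tau_*/(3\varepsilon^2)$,*
$$\|u(0)\|_s^2=(4+o(1))\varepsilon^2P^{2s}\mathcal N(0),\qquad \|u(T)\|_{H^s}^2\ge(2-o(1))\varepsilon^2P^{2s}\mathcal N(\tau_*). \tag{11}$$
*Here $o(1)\to0$ as $\varepsilon+1/\lambda\to0$.*

*Proof.* For $\xi=(j,Y,E)\in\mathbb Z\times\mathbb Z^2\times\mathbb Z$ put
$$\theta_\xi=PE(x_1-t)+\lambda Y\cdot(x_2,x_3)-jmt.$$
The operator $\mathcal L=\partial_t^2-\Delta+m^2$ multiplies $e^{i\theta_\xi}$ by
$$d_\xi=\lambda^2(|Y|^2-jE)-(j^2-1)m^2.$$
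Let $\tau=3\varepsilon^2t/(2P)$, and define $u_1$ and the coefficients $F_\xi$ by
$$u_1=\varepsilon\sum_{y\in\Lambda}z_y(\tau)e^{i\theta_{\hat y}}+\text{c.c.},\qquad u_1^3=\varepsilon^3\sum_\xi F_\xi(\tau)e^{i\theta_\xi}.$$
The last sum is over the fixed finite set of $\xi=\pm\hat y_1\pm\hat y_2\pm\hat y_3$. In it $j\in\{\pm1,\pm3\}$ and $E$ is odd.

Third harmonics are non-resonant: if $j=\pm3$, then $|d_\xi|\ge8m^2$ for large $\lambda$. If $j=\pm1$, then either $|d_\xi|\ge\lambda^2$ or $\xi=\pm\hat Y$. In the latter case $Y\in\Lambda$ because $\Lambda$ is closed, and $F_{\hat Y}=3i|Y|^2z_Y'$ by (2). Set
$$\tilde u=u_1-\varepsilon^3\sum_{d_\xi\ne0}d_\xi^{-1}F_\xi(\tau)e^{i\theta_\xi}.$$

We estimate in the Wiener algebra, with norm $\|f\|_W=\sum|\hat f(k)|$. Direct differentiation gives
$$\mathcal Lu_1=-3i\varepsilon^3\sum_y(|y|^2+m/P)z_y'e^{i\theta_{\hat y}}+\text{c.c.}+O(\varepsilon^5).$$
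Up to $O(\varepsilon^3/P+\varepsilon^5)$, this cancels the resonant part of $u_1^3$. The corrector cancels the non-resonant part. Its slow time derivatives contribute $O(\varepsilon^3\cdot P\cdot\varepsilon^2/P)$, and $\tilde u^3-u_1^3=O(\varepsilon^5)$. Hence on $[0,T]$,
$$\|\tilde u\|_W\le C\varepsilon,\qquad\|\mathcal L\tilde u+\tilde u^3\|_W\le C\varepsilon^3(P^{-1}+\varepsilon^2).$$

Let $u$ solve (1) with the Cauchy data of $\tilde u$. These data change sign under $x_1\mapsto x_1+\pi/P$, so $u$ does too, by uniqueness. All Fourier modes of $u$ and $\tilde u$ therefore have $|k_1|\ge P$, and Duhamel's formula gains a factor $1/P$. As long as $\|u-\tilde u\|_W\le\varepsilon$,
$$\|(u-\tilde u)(t)\|_W\le\frac CP\int_0^t\Big(\varepsilon^2\|u-\tilde u\|_W+\varepsilon^3(P^{-1}+\varepsilon^2)\Big)dt'.$$
Since $\varepsilon^2T/P$ is fixed, Gronwall's lemma and continuity give $\|u-\tilde u\|_W\le C\varepsilon(P^{-1}+\varepsilon^2)$ on $[0,T]$.

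Thus $|\hat u(T,\pm k(y))|=\varepsilon(|z_y(\tau_*)|+o(1))$. As $|k(y)|\sim P|y|^2$, the second part of (11) follows. The first part follows from the explicit data, which have boundedly many modes, all of frequency $O(P)$. ∎

*Proof of Theorem 1(a).* Use (10), take $\varepsilon=P^{-s}$, and let $\lambda\to\infty$. ∎

*Proof of Theorem 2.* Take $\Gamma=5K^2$, fix $\lambda$ large, and define $\varepsilon$ by $5\varepsilon^2P^{2s}\mathcal N(0)=\delta^2$. ∎

*Proof of Theorem 1(c).* For an integer $N\ge2$, let $O_N$ be the set of $m>0$ such that, for each $s\in[1+1/N,N]$, some smooth solution has $\|u(0)\|_s<1/N$ and $\|u(T)\|_{H^s}>N$ for some $T>0$. For fixed data and $T$ these inequalities are open in $(m,s)$. By compactness of the interval of $s$, the set $O_N$ is open. It contains the positive rationals by (a). Take $\bigcap_NO_N$. ∎

## 6. Arbitrary masses

We now prove Theorem 1(b). A small spatially constant oscillation will shift the mass felt by the high frequencies to a nearby rational value $\mu$. This oscillation is much larger than the carriers, so we replace the Gronwall argument by a normal form. We work in the $\ell^1$ setting of [10]. As in [3], we keep the terms that preserve the total action of the remaining modes.

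### 6.1 Setting

Fix $m>0$, $1<s<2$, and $\Lambda,z,\tau_*$ satisfying (10). Let $h$ be a positive integer, to be fixed in Lemma 8. For integers $\lambda\to\infty$ put
$$P=\Big\lfloor\frac{\lambda^2}{2m}\Big\rfloor-h,\qquad\mu=\frac{\lambda^2}{2P},\qquad\nu=\mu^2-m^2,\qquad\eta=\frac{P^{-s}}{\sqrt\nu}.$$
Constants never depend on $\lambda$. Since $mh/P\le\mu-m\le m(h+1)/P$,
$$\nu\asymp P^{-1},\qquad\nu/\mu\ge mh/P,\qquad\eta\asymp P^{1/2-s}.$$

With $u=\sqrt\nu\,v$, equation (1) becomes $v_{tt}-\Delta v+\mu^2v+\nu(v^3-v)=0$. Restrict to Fourier modes $k\in P\mathbb Z\times\lambda\mathbb Z^2$, and put
$$\omega_k=\sqrt{|k|^2+\mu^2},\qquad\psi_k=\tfrac12\big(\hat v(k)+i\hat v_t(k)/\omega_k\big).$$
Then $\omega_k\ge\lambda$ for $k\ne0$. For $k(y)=(P|y|^2,\lambda y)$ we have $\omega_{k(y)}=P|y|^2+\mu$. The equation is
$$2i\omega_k\dot\psi_k=\partial_{\bar\psi_k}H,\qquad H=H_2+\nu F,\qquad H_2=2\sum\omega_k^2|\psi_k|^2,\qquad F=\int\Big(\frac{v^4}4-\frac{v^2}2\Big).$$
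The Poisson bracket is $\{F,G\}=\sum_k(2i\omega_k)^{-1}(\partial_{\psi_k}F\,\partial_{\bar\psi_k}G-\partial_{\bar\psi_k}F\,\partial_{\psi_k}G)$. We call its $k$-th term the *contraction at $k$*.

Write $\psi'=(\psi_k)_{k\ne0}$, $\psi_k^+=\psi_k$ and $\psi_k^-=\bar\psi_k$. The *degree* of a monomial is the number of its factors with nonzero index. A real polynomial is *admissible* if it has uniformly bounded coefficients, and its monomials $\prod\psi_{k_i}^{\sigma_i}$ have boundedly many factors and zero momentum, $\sum\sigma_ik_i=0$. Such a polynomial has no terms of degree one.

Let $\|\cdot\|$ be the $\ell^1$ norm, and let $\|\psi\|_*=\sum e^{|k|/P}|\psi_k|$. We use three standard facts.

- By Young's inequality, the gradient of an admissible polynomial is a polynomial map with uniform bounds in both norms.
- Brackets of admissible polynomials are admissible, since momentum determines the contracted index. Contractions at $k\ne0$ gain a factor $1/\lambda$.
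- The time-one flow $\Phi$ of an admissible generator is symplectic and close to the identity, provided the generator has a factor $\nu$, or has degree at least three and $\psi'$ is small. Its vector field gains a factor $1/\omega_k$. So $\Phi$ preserves smoothness, and $D\Phi$ and its inverse are uniformly bounded for the norm $\sum\omega_k|\xi_k|$. Composition with $\Phi$ therefore preserves $\ell^1$ gradient bounds. This controls the Taylor remainder of a truncated Lie series.

The unbounded term $H_2$ enters the Lie series only through homological equations. All our Hamiltonians are even under $\psi\mapsto-\psi$.

### 6.2 Averaging the background

Put $I=|\psi_0|^2$.

**Lemma 7.** *On bounded sets there is a symplectic map, moving $\psi_0$ by $O(\nu)$ and $\psi'$ by $O(\nu)$ times its size in either norm, that transforms $H$ into*
$$H_0+\nu F_{\ge3}+\mathcal R,\qquad H_0=H_2+\nu f(I)+\nu\sum_{k\ne0}g_k(I)|\psi_k|^2.$$
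*Here $\|\nabla\mathcal R\|=O(\nu^{80})$. The polynomial $F_{\ge3}$ is admissible, and equals the part of $F$ of degree at least three plus terms of degree at least three with coefficients $O(\nu)$. Moreover, coefficientwise,*
$$f=\tfrac32I^2-I+O(\nu),\qquad g_k=g+O(\nu\omega_k^{-2}),\qquad g=6I-1+O(\nu), \tag{12}$$
*where the real polynomial $g$ does not depend on $k$.*

*Proof.* A monomial of degree at most two is $\psi_0^a\bar\psi_0^b$ times one of the following: $1$; a *diagonal* factor $|\psi_k|^2$; or a *pair* factor $\psi_k\psi_{-k}$ or its conjugate. For $l=1,\dots,80$, remove from the coefficient of $\nu^l$ all pair terms, and all other terms of degree at most two with $a\ne b$. Use a generator $\nu^l\chi_l$, where $\{H_2,\chi_l\}$ is minus these terms.

The divisor of a pair term is $(a-b)\mu\pm2\omega_k$, of modulus at least $\omega_k$. The other divisors have modulus at least $\mu$. So $\chi_l$ is admissible, with pair coefficients $O(1/\omega_k)$. The terms of $F$ of degree at most two that remain are $\frac32I^2-I+(6I-1)\sum_{k\neq0}|\psi_k|^2$. This proves everything except the dependence of $g_k$ on $k$.

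Call a polynomial *flat* if each diagonal coefficient is independent of $k$ up to $O(\omega_k^{-2})$. Suppose $G$ and $\chi_l$ are flat. Diagonal terms of $\{G,\chi_l\}$ can arise in two ways.

- A contraction at $0$ of a diagonal term with a term of degree zero gives a flat result.
- A contraction at $k\ne0$ of two pair terms gives $O(\omega_k^{-1}\cdot\omega_k^{-1})$.

Indeed, the contraction at $k$ of two diagonal terms vanishes, and that of a diagonal term with a pair term is a pair term. By induction the coefficient of every $\nu^l$, $l\ge1$, is flat. For $l=1$ the diagonal coefficients are exactly independent of $k$. This gives (12). ∎

Let $I_*=1/6+O(\nu)$ be the nearby zero of $g$.

### 6.3 Removing the interactions with other modes

Write $\psi_0=\sqrt I\,e^{i\varphi}$. Monomials now have the form
$$a(I)e^{i\ell\varphi}\prod\psi_{k_i}^{\sigma_i},\qquad k_i\ne0,$$
with bounded $|\ell|$, and with $a$ bounded and analytic on a fixed disc about $1/6$ of radius at most $1/20$. The three facts of §6.1 remain valid if we shrink the disc slightly at each step. By evenness, $\ell$ and the degree have the same parity.

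Call the modes $k(y)$, $y\in\Lambda$, *tangential*, and the other nonzero modes *normal*. Let $j$ be the sum of the signs of the tangential factors. Call a monomial of degree between $3$ and $80$ *removable* in the following cases:

- **(A)** It has no normal factor, and $(\ell,j)\ne(0,0)$.
- **(B)** It has exactly one normal factor.
- **(C)** It has exactly two normal factors, of equal sign, and either $\ell\ne0$ or one of their indices has first component at most $0$.

Its divisor with respect to $H_0$ is
$$\mathcal D(I)=\ell\Big(\mu+\frac{\nu f'(I)}{2\mu}\Big)+\sum_i\sigma_i\Big(\omega_{k_i}+\frac{\nu g_{k_i}(I)}{2\omega_{k_i}}\Big).$$
The bound on $|\ell|$ throughout the construction depends only on the number of steps, and not on $h$.

**Lemma 8.** *If $h$ is fixed large enough, there is $c>0$ such that $|\mathcal D|\ge c\nu$ for all removable monomials and all large $\lambda$.*

*Proof.* By conjugation, assume that the normal factors have sign $-$. For $k=(PE,\lambda Y)$ put $\kappa_k=\omega_k-PE>0$. This equals $\mu$ on tangential modes. Zero momentum gives
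$$\mathcal D=(\ell+j)\mu-\sum_{\rm normal}\kappa_k+\frac{\ell\nu f'(I)}{2\mu}+o(1/P).$$
If some normal $\kappa_k$ exceeds $(|\ell|+|j|+1)\mu$, then $|\mathcal D|\ge\mu/2$. This covers every normal factor with $E\le0$, since then $\kappa_k\ge\lambda$.

Otherwise each normal factor has $E\ge1$ and bounded $\kappa_k$. Zero momentum then bounds $E$. From $\kappa_k(2PE+\kappa_k)=\mu^2+2P\mu|Y|^2$ we get
$$\kappa_k=\mu\frac{|Y|^2}E+\frac{\mu^2-\kappa_k^2}{2PE}. \tag{13}$$
Consequently, for large $\lambda$,
$$\Big|\mathcal D-\mu\rho-\frac{\ell\nu f'(I)}{2\mu}\Big|\le\frac{C_1}P,\qquad\rho=\ell+j-\sum_{\rm normal}\frac{|Y|^2}E.$$
Here $C_1$ is independent of $h$, and $\rho$ is rational with bounded denominator. There are three cases.

If $\rho\ne0$, then $|\mathcal D|$ is bounded below by a positive constant.

If $\rho=0$ and $\ell\ne0$, use $|f'|\ge1/4$. Then $|\mathcal D|\ge(mh/8-C_1)/P\ge1/P$ once $h$ is large.

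If $\rho=\ell=0$, the monomial must be of type (B). Its normal index satisfies $(j,Y,E)=\sum\sigma_i\hat y_i$, summed over the tangential factors, and $|Y|^2=jE$. So $j\ge0$. If $j=1$, closedness of $\Lambda$ would make this index tangential. Hence $j^2\ne1$, and (13) gives
$$\mathcal D=\frac{(j^2-1)\mu^2}{2PE}+o(1/P).$$
This is the non-resonance of higher harmonics. Since $\nu\asymp1/P$, the lemma follows. ∎

For $d=3,\dots,80$ in turn, remove the removable terms $\nu\mathfrak m$ of degree $d$ with the generator $\chi=\sum i\nu\mathfrak m/\mathcal D$. It is admissible by Lemma 8, and
$$\{H_0,\chi\}=-\nu\sum\mathfrak m+\nu\cdot(\text{admissible terms of degree }d+2).$$
All other new terms have degree greater than $d$ and retain the factor $\nu$. New terms of degree four arise only from contracting two cubic terms at $k\ne0$, so their coefficients are $O(\nu/\lambda)$.

Consider the region where $I$ is near $1/6$ and $\psi'=O(\eta)$, in either norm. There these maps move all variables by $O(\eta^2)$ in that norm. Writing $\zeta$ for the normal variables, we obtain the Hamiltonian
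$$H_0+\nu(Z+Z_2+Z_3)+\mathcal R,\qquad\|\nabla\mathcal R\|=O(\eta^{80}+\nu^{80})=O(P^{-40}). \tag{14}$$
Its terms are admissible and have the following properties.

- $Z$ depends only on $I$ and the tangential modes. Its monomials have $j=0$ and degree at least four, so it commutes with $H_2$. Up to coefficients $o(1)$, its quartic part is
$$\tfrac32\sum_{\hat y_1-\hat y_2+\hat y_3=\hat y_4}\psi_{k(y_1)}\bar\psi_{k(y_2)}\psi_{k(y_3)}\bar\psi_{k(y_4)}.$$
- $Z_2$ is quadratic in $\zeta$. In its terms of type $\zeta\zeta$ or $\bar\zeta\bar\zeta$, both normal indices have first component at least $P$, and $\ell=0$. By parity, these terms have at least two tangential factors.
- $Z_3$ is at least cubic in $\zeta$.

### 6.4 Proof of Theorem 1(b)

In the new variables take the data
$$I=I_*,\qquad\varphi=0,\qquad\psi_{k(y)}=\eta z_y(0),\qquad\zeta=0.$$
The corresponding data for (1) have finite $\|\cdot\|_*$ norm, so they are smooth. Put
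$$\tau=\frac{3\nu\eta^2t}{2P},\qquad\psi_{k(y)}(t)=\eta e^{-i\omega_{k(y)}t}\tilde z_y(\tau),\qquad T=\frac{2P\tau_*}{3\nu\eta^2}.$$
Then $T\asymp P^{1+2s}$, so $T\le P^5$. Consider the largest interval $[0,T']\subset[0,T]$ on which
$$\|\zeta\|\le P^{-20},\qquad|I-I_*|\le P^{-20},\qquad\|\tilde z-z\|\le1. \tag{15}$$
We improve each of these bounds.

*Normal modes.* By (14) and (15),
$$2i\omega_k\dot\zeta_k=(2\omega_k^2+\nu g_k(I))\zeta_k+\nu\partial_{\bar\zeta_k}Z_2+e_k,\qquad\|e\|\le CP^{-40}.$$
Let $\mathcal A=\sum\omega_k|\zeta_k|^2$. The real diagonal term and the terms of $Z_2$ of type $\zeta\bar\zeta$ do not contribute to $\dot{\mathcal A}$, since they are invariant under a common rotation of the phases of $\zeta$. By zero momentum and Cauchy–Schwarz, the other terms of $Z_2$ contribute at most $C\nu\eta^2\sum_{\omega_k\ge P}|\zeta_k|^2$. Hence
$$\dot{\mathcal A}\le C\frac{\nu\eta^2}P\mathcal A+CP^{-40}\mathcal A^{1/2}.$$
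Since $\nu\eta^2T/P$ is fixed, Gronwall's lemma gives $\mathcal A^{1/2}\le CP^{-35}$.

There are $O(P^{18})$ modes with $|k|\le P^6$. By Cauchy–Schwarz they contribute $O(P^{-26})$ to $\|\zeta\|$. For the other modes the equation gains $1/\omega_k\le P^{-6}$, so
$$\sum_{|k|>P^6}|\zeta_k(t)|\le CP^{-6}\int_0^t(\|\zeta\|+P^{-40})\,dt'\le CP^{-21}.$$
Thus $\|\zeta\|\le CP^{-21}$.

*The background.* Only $Z_2$, $Z_3$ and $\mathcal R$ depend on $\varphi$. So $|\dot I|\le CP^{-40}$ and $|I-I_*|\le CP^{-35}$.

*Tangential modes.* Since $Z$ commutes with $H_2$, the fast phases cancel. Uniformly on the interval,
$$i\Big(|y|^2+\frac\mu P\Big)\tilde z_y'=\sum_{\hat y_1-\hat y_2+\hat y_3=\hat y}\tilde z_{y_1}\overline{\tilde z_{y_2}}\tilde z_{y_3}+\frac{g_{k(y)}(I)}{3\eta^2}\tilde z_y+o(1).$$
The error collects the quartic corrections, the higher terms of $Z$, which give $O(\eta^2)$, and $O(P^{-40}/(\nu\eta^3))$ from $Z_2,Z_3,\mathcal R$. By (12) and $g(I_*)=0$,
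$$\frac{|g_{k(y)}(I)|}{\eta^2}\le C\frac{\nu P^{-2}+P^{-20}}{\eta^2}=O(P^{2s-4})=o(1).$$
This is the step that requires $s<2$. Comparison with (2) on the fixed interval $[0,\tau_*]$ gives $\|\tilde z-z\|=o(1)$.

All three bounds in (15) improve for large $\lambda$. Hence $T'=T$.

Finally, undo the changes of variables. They alter $\psi'$ by $O(\eta^2+\nu\eta)=o(\eta)$, in $\|\cdot\|_*$ at time $0$ and in $\|\cdot\|$ at time $T$. Recall that $u=\sqrt\nu\,v$ and $\sqrt\nu\,\eta=P^{-s}$. The zero mode of $(u,u_t)$ is $O(\sqrt\nu)=o(1)$, and $\langle k\rangle^s\le CP^se^{|k|/P}$. Therefore
$$\|u(0)\|_s^2=4\mathcal N(0)+o(1).$$
At time $T$ we have $|\hat u(T,\pm k(y))|=P^{-s}(|z_y(\tau_*)|+o(1))$, so
$$\|u(T)\|_{H^s}^2\ge2\mathcal N(\tau_*)-o(1).$$
By (10), $\|u(0)\|_s<\delta$ and $\|u(T)\|_{H^s}>K$ for large $\lambda$. ∎
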